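\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Hd}{\mathcal{H}_{\mathbf d}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Complex H\'enon maps whose Julia set is a manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H$ be a composition of complex H\'enon maps of degrees $d_1,\dots,d_m$, and let $J^+$ be the boundary of its forward escaping set. Suppose that $H$ is hyperbolic and that $J^+$ is a topological $3$-manifold. We show that the cyclic sequence $(d_1,\dots,d_m)$ then determines $H$ up to topological conjugacy on the whole of $\C^2$. The Jacobian is not assumed to be small, and the maps being compared are not assumed to lie in the same hyperbolic component. In particular, every quadratic map of this kind is conjugate to Hubbard's model in $\R^4$. The proof uses a Schwarz lemma on the critical locus to push $J^+$ towards infinity, where the topology of the map no longer depends on its coefficients.
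\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In one complex variable, two hyperbolic polynomials of the same degree whose Julia sets are Jordan curves can be joined by a path of such polynomials. This is proved by quasiconformal surgery. No such surgery is available for polynomial automorphisms of $\C^2$, and so it is hard to compare two maps that are not already known to be close to each other.

By a theorem of S.~Friedland and J.~Milnor \cite{FM}, a polynomial automorphism of $\C^2$ with positive entropy is conjugate to a composition $H$ of H\'enon maps $(x,y)\mapsto(p_j(x)-a_jy,x)$. Let $U^+$ and $U^-$ be its forward and backward escaping sets, $J^\pm$ their boundaries, and $J=J^+\cap J^-$. The set $J^+$ is never a $C^1$ manifold \cite{BK}, but it can be a topological $3$-manifold. This is the two-dimensional counterpart of a Jordan curve Julia set. We call $H$ \emph{solenoidal} if it is hyperbolic and $J^+$ is a topological $3$-manifold.

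Most of what is known about such maps comes from perturbing a polynomial. J.~Hubbard and R.~Oberste-Vorth \cite{HOV2} and J.~E.~Forn\ae ss and N.~Sibony \cite{FS} described their Julia sets when the Jacobian is small. In the quadratic case R.~Tanase \cite{T} realized $J^+$ as the quotient of $\s^1\times\C$ by a discrete group, and S.~Bonnot \cite{Bo} proved a conjecture of Hubbard which gives a model for the dynamics on all of $\C^2$. Both results require a small Jacobian. The structural stability theorem of G.~Buzzard and A.~Jenkins \cite{BJ} carries a global model along any path of hyperbolic maps. We do not know, however, whether every solenoidal map can be reached by such a path. For an arbitrary hyperbolic map with connected Julia set, E.~Bedford and J.~Smillie \cite{BS6,BS7} gave models for the subsets $J$ and $J^-\cap U^+$.

In this article we classify all solenoidal maps up to topological conjugacy on $\C^2$. Theorem \ref{thm:main} states that two solenoidal maps with the same degrees $d_j=\deg p_j$ are conjugate. By Theorem \ref{thm:class}, the conjugacy classes correspond exactly to the finite cyclic sequences of integers $d_j\geq2$. In degree two, Corollary \ref{cor:quadratic} identifies all the H\'enon maps to which Hubbard's model applies.

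The difficulty lies in the attracting basin bounded by $J^+$. A conjugacy has to respect the way in which the lamination $J^-$ is embedded in this four-dimensional domain, and there is no perturbative picture to describe that embedding. We avoid looking inside the basin. In Sections \ref{sec:slices} and \ref{sec:coord} we extend the B\"ottcher coordinate across $J^+$ and obtain an invariant collar. In Section \ref{sec:critical} we prove that the product of the two Green functions has no critical points along the hypersurfaces of constant external angle. The argument follows L.~Ahlfors' proof of the Schwarz lemma \cite{A1}, applied on the critical locus studied in \cite{BS5} and \cite{LR}. As a result, the complement of $J^-$ in the basin can be stretched until its boundary lies near infinity. In Section \ref{sec:triv} we show that the stretched domain is the same for all maps of given degrees, hyperbolic or not. The conjugacy is assembled in Section \ref{sec:main}, and Section \ref{sec:beyond} says what remains open.

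\section{Preliminaries}\label{sec:prelim}

Fix $\mathbf d=(d_1,\dots,d_m)$ with $d_j\geq2$, and put $d=d_1\cdots d_m$. Let $\Hd$ be the family of maps
\[
H=H_m\circ\dots\circ H_1,\qquad H_j(x,y)=(p_j(x)-a_jy,\,x),
\]
where $p_j$ is monic of degree $d_j$ and $a_j\in\C^*$. The parameter space is a connected complex manifold. The Jacobian of $H$ is $a=a_1\cdots a_m$. Permuting the factors cyclically gives a polynomially conjugate map.

Let $K^+$ and $K^-$ be the sets of points with bounded forward and bounded backward orbit. Put $U^\pm=\C^2-K^\pm$, $J^\pm=\partial K^\pm$ and $J=J^+\cap J^-$. The Green functions
\[
G^\pm=\lim_{n\to\infty}d^{-n}\log^+\|H^{\pm n}\|
\]
are continuous in the point and in the parameters. The function $G^\pm$ vanishes exactly on $K^\pm$, is pluriharmonic on the connected open set $U^\pm$, and satisfies $G^\pm\circ H=d^{\pm1}G^\pm$. The sum $G^++G^-$ is proper on $\C^2$.

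It follows that $H$ acts freely and properly discontinuously on $U^-$. The function $G^+G^-$ is invariant, and it is proper on the quotient manifold $U^-/H$.

\begin{lemma}[Hubbard, Oberste-Vorth \cite{HOV1}; see also \cite{BS6}]\label{lemma:phi}
For $R$ large there are holomorphic functions
\begin{align*}
\varphi^+&=x\,(1+O(1/|x|))\quad\text{on }\{|x|\geq R,\ |y|\leq2|x|\},\\
\varphi^-&=y\,(1+O(1/|y|))\quad\text{on }\{|y|\geq R,\ |x|\leq2|y|\},
\end{align*}
such that $\varphi^+\circ H=(\varphi^+)^d$, $G^+=\log|\varphi^+|$ and $G^-=\log|\varphi^-|+\mathrm{const}$. They depend holomorphically on the parameters, and the estimates are locally uniform in $\Hd$.
\end{lemma}

In particular the holomorphic $1$-form $\partial G^\pm$ has no zeros on $U^\pm$. The \emph{external angle}
\[
\theta:U^+\to\R\big/2\pi\Z[1/d],\qquad \theta=d^{-n}\arg(\varphi^+\circ H^n)\quad(n\text{ large}),
\]
satisfies $\theta\circ H=d\cdot\theta$. Locally it lifts to a real function, smooth in the point and in the parameters, for which $G^++i\theta$ is holomorphic. Two such lifts differ by a constant, so the $1$-form $\mathrm d\theta$ is well defined.

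The map $H$ is \emph{hyperbolic} if $J$ is a hyperbolic set. The following facts are also collected in \cite[\S2]{DL}.

\begin{thm}[Bedford, Smillie \cite{BS1,BS2,BS7}]\label{thm:hyp}
Let $H$ be hyperbolic.
\begin{itemize}
\item[(a)] Near $J$, the sets $J^+$ and $J^-$ are laminated by the local stable and unstable manifolds of points of $J$, and $J$ has local product structure.
\item[(b)] The stable and unstable manifolds of a saddle point are dense in $J^+$ and $J^-$. The interior of $K^+$ is a finite union of attracting basins, each with boundary $J^+$.
\item[(c)] If $|a|<1$, then $J^+=W^s(J)$, and $K^-=J^-$ is the disjoint union of the lamination $W^u(J)$ and the attracting cycles.
\item[(d)] For $x\in J$ there is a biholomorphism $\psi_x:\C\to W^u(x)$ with $\psi_x(0)=x$ and $\|\psi_x'(0)\|=1$. Up to a rotation of $\C$, it depends continuously on $x$.
\end{itemize}
\end{thm}

\begin{thm}[Bedford, Smillie \cite{BS6,BS7}]\label{thm:conn}
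Suppose that for some saddle point $p$, some component of $W^u(p)\cap U^+$ is simply connected. Then $\varphi^+$ extends continuously to $J^-\cap U^+$, with $\varphi^+\circ H=(\varphi^+)^d$. If $H$ is also hyperbolic, then $J^-\cap U^+$ is homeomorphic to the inverse limit of $z\mapsto z^d$ on $\C-\overline\D$. In particular its transversals are totally disconnected.
\end{thm}

\begin{defn}
A map $H\in\Hd$ is \emph{solenoidal} if it is hyperbolic and $J^+$ is a topological $3$-manifold without boundary.
\end{defn}

\noindent\textbf{The perturbative case.} Let $p_j(x)=x^{d_j}$ and let all the $|a_j|$ be small. The graph transform argument of \cite{HOV2} and \cite{FS}, applied to each factor in turn, shows that $H$ is hyperbolic. It also gives solid tori $T_j\simeq\s^1\times\{|y|\leq2\}$, $j\in\Z/m\Z$, close to $\{|x|=1,\ |y|\leq2\}$, such that $H_j$ embeds $T_{j-1}$ into the interior of $T_j$ by a map of the form
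\begin{equation}\label{eq:cable}
(\xi,y)\mapsto(\xi^{d_j},\,\xi+o(1)).
\end{equation}
Moreover $J^+=\bigcup_{n\geq0}H^{-n}(T_0)$ and $J=\bigcap_{n\geq0}H^n(T_0)$. Thus every family $\Hd$ contains solenoidal maps.

\section{The unstable slices of $J^+$}\label{sec:slices}

For $x\in J$ put $L_x=\psi_x^{-1}(J^+)\subset\C$.

\begin{prop}\label{prop:slices}
Let $H$ be solenoidal. Then $|a|<1$, and the interior of $K^+$ is the basin $B$ of an attracting fixed point $q$. The sets $L_x$ are quasilines, with a constant independent of $x$. The two sides of $L_x$ are $\psi_x^{-1}(U^+)$ and $\psi_x^{-1}(B)$.
\end{prop}

\begin{proof}
The manifold $J^+$ is closed in $\R^4$, and it is connected because it has a dense leaf. By Alexander duality its complement has exactly two components. One of them is $U^+$, so the interior of $K^+$ is nonempty and connected. The first assertion now follows from Theorem \ref{thm:hyp}(b).

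Near $x\in J$, the set $J^+$ is homeomorphic to $X\times\D$, where $X$ is a neighborhood of $0$ in $L_x$. As a factor of a $3$-manifold, $X$ is a homology $1$-manifold, hence a $1$-manifold \cite[\S V.16]{Br}. Cover $J$ by finitely many product charts whose unstable factor is an arc. We obtain constants $\rho,D>0$ such that, for every $x\in J$, the set $L_x$ has diameter at least $\rho$, and each point of $L_x$ of modulus less than $\rho$ is joined to $0$ by an arc of $L_x$ of diameter at most $D$.

In the coordinates $\psi_x$ the map $H$ is linear. Its multipliers have modulus at most some constant $A$, and their products along orbits grow exponentially. So every nonzero $z\in L_x$ has an iterate, positive or negative, of modulus in $[\rho/A,\rho)$. Hence $z$ is joined to $0$ by an arc of $L_x$ of diameter at most $(AD/\rho)|z|$. Any point of $L_x$ can serve as base point, so $L_x$ is connected and has bounded turning. It is unbounded, because it is the image of $L_{H^{-n}(x)}$ under an arbitrarily large dilation. By Ahlfors' criterion \cite{A2} it is a quasiline with a uniform constant.

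Each side of $L_x$ is mapped into $U^+$ or into $B$. At least one is mapped into $U^+$, since $\psi_x$ is unbounded and takes values in $K^-$. The local stable manifolds near $x$ form a holomorphic motion, which extends to a motion of the plane \cite{S}. Consequently every point of $\C^2-J^+$ close to $x$ can be joined to $W^u(x)$ in $\C^2-J^+$. As $x\in\partial B$, the other side is mapped into $B$.
\end{proof}

\begin{remark}
Conversely, let $H$ be hyperbolic with $|a|<1$, and suppose that $L_p$ is a $1$-manifold for one saddle point $p$. The leaf $W^u(p)$ crosses every product chart, so $J^+$ is a manifold near $J$, and then everywhere by invariance. For such maps our hypothesis can therefore be read from a single picture of an unstable slice.
\end{remark}

From now on, for a solenoidal map, we write
\[
\Lambda=W^u(J)=K^--\{q\},\qquad M=J^+\cap U^-=J^+-J .
\]
The quotient $M/H$ is compact. By Proposition \ref{prop:slices}, Theorem \ref{thm:conn} applies and every leaf of $\Lambda$ meets $U^+$. Hence all transversals of $\Lambda$ are totally disconnected, and $K^-$ has topological dimension two. By \cite[Theorem IV.4]{HW},
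\begin{equation}\label{eq:nonsep}
Q-K^-\text{ is connected and dense in }Q,\text{ for every domain }Q\subset\C^2 .
\end{equation}

\section{A B\"ottcher coordinate on both sides of $J^+$}\label{sec:coord}

In this section $H$ is solenoidal. We extend $\log\varphi^+$ first to $\Lambda$ and then to a neighborhood of $J^+$. The extension is not holomorphic in the basin.

\begin{lemma}\label{lemma:leaf}
There is a proper continuous map $u:\Lambda\to\C/2\pi i\Z$ with $u\circ H=d\cdot u$ and the following properties.
\begin{itemize}
\item[(a)] For $x\in J$, a lift of $u\circ\psi_x$ is a homeomorphism of $\C$. It maps $\psi_x^{-1}(U^+)$ and $\psi_x^{-1}(B)$ diffeomorphically onto the right and left half-planes.
\item[(b)] The map $u$ extends smoothly to a neighborhood of $\Lambda-J$ in $\C^2$, and $u\circ H=d\cdot u$ near $\Lambda-J$. Near $\Lambda\cap U^+$ the extension is a branch of $G^++i\theta$.
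\item[(c)] Every continuum contained in a fiber of $u|_\Lambda$ is a point.
\end{itemize}
\end{lemma}

\begin{proof}
The function $G^+\circ\psi_x$ is positive and harmonic on $\psi_x^{-1}(U^+)$ and vanishes on $L_x$. So there is a conformal map $\alpha_x$ from the right half-plane onto this domain, fixing $0$ and $\infty$, with $G^+(\psi_x\alpha_x(s))=\re s$. Let $\beta_x$ be the conformal map from the left half-plane onto $\psi_x^{-1}(B)$ which fixes $0$ and $\infty$ and has $\beta_x(i)=\alpha_x(i)$.

By Proposition \ref{prop:slices}, these maps extend to quasiconformal homeomorphisms of $\C$ of bounded dilatation. Normalized families of such homeomorphisms are compact, and $U^+$ and $B$ are open. It follows that $\psi_x\alpha_x$, $\psi_x\beta_x$ and the increasing homeomorphism $\alpha_x^{-1}\beta_x$ of $i\R$ depend continuously on $x$, uniformly on compact subsets of their closed domains.

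Let $E_x$ be the Beurling--Ahlfors extension of $\alpha_x^{-1}\beta_x$ to the left half-plane \cite{A2}. It is a $C^1$ diffeomorphism which depends continuously on $x$, together with its derivative. Put $u_x=\log\varphi^+(\psi_x\alpha_x(1))-1$ and define
\[
u(\psi_x\alpha_x(s))=u_x+s,\qquad u(\psi_x\beta_x(s))=u_x+E_x(s).
\]
On $\Lambda\cap U^+$ this is $\log\varphi^+$. The Beurling--Ahlfors extension commutes with affine maps of the half-plane. Therefore $u$ does not depend on the base point chosen on a leaf, and $u\circ H=d\cdot u$. The continuous dependence on $x$ and the compactness of $J$ show that $u$ is continuous and proper. It satisfies (a). Near $\Lambda\cap U^+$, the extension in (b) is the appropriate branch of $d^{-n}\log(\varphi^+\circ H^n)$.

To obtain (b) in the basin we modify $u$ slightly. Write $A[s,t]=\{z\in\Lambda:\ s\leq-\re u(z)\leq t\}$. On $A[1/d,d^2]$ we can approximate $u$, in the $C^1$ norm along the leaves, by a map $v$ which is smooth on a neighborhood in $\C^2$. Indeed, in a flow box we split the transversal into small open and closed pieces and use, near each piece, the restriction of $u$ to one plaque. We then patch the flow boxes by a fixed partition of unity.

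The function $e=v\circ H-d\cdot v$ is small near $A[1/d,d]$, so we regard it as complex valued. Fix a smooth function $\chi$ equal to $1$ near $A[1,1]$ and to $0$ near $A[d,d]$, and put $\tilde v=v+\chi e/d$. Then $\tilde v\circ H=d\cdot\tilde v$ near $A[1,1]$. Thus the germ of $\tilde v$ along $A[1,d]$ extends, by the functional equation, to a smooth germ along $\Lambda\cap B$.

If the approximation is good enough, then on each leaf $\tilde v=u+g(u)$, where $|g(s)|\leq\frac12|\re s|$ and $\|Dg\|\leq\frac12$. These bounds hold on $A[1,d]$ and are invariant under $H$. Extended by zero to the right half-plane, $g$ is $\frac12$-Lipschitz on $\C$. So if we replace $u$ by $\tilde v$ on $\Lambda\cap B$, it remains continuous and proper, and (a) still holds.

Finally, a small continuum in $\Lambda$ lies in a single plaque, and $u$ is locally injective on each leaf. This proves (c).
\end{proof}

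\begin{prop}[\textbf{Extension across $J^+$}]\label{prop:ext}
There are $\delta,\eta>0$, a bounded open neighborhood $\cU$ of $J$, and a continuous extension $u:\cU\to\C/2\pi i\Z$ of $u|_{\Lambda\cap\cU}$ with the following properties. Let $\cN=\bigcup_{n\in\Z}H^n(\cU)$, a neighborhood of $J^+\cup\Lambda$.
\begin{itemize}
\item[(a)] The functions $\re u$ and $\im u$ extend to functions $r:\cN\to\R$ and $\theta:\cN\to\R/2\pi\Z[1/d]$ which $H$ multiplies by $d$. We have $r<0$ on $B$ and $r=0$ on $J^+$. On $U^+$ we have $r=G^+$, and $\theta$ is the external angle.
\item[(b)] The set $\{z\in\cN:\ |r|\leq\delta/2,\ G^-\leq\eta/2\}$ is a compact subset of $\cU$.
\item[(c)] The local branches of $u=r+i\theta$ are smooth submersions off $J^+$. Near $J^+$ their fibers are the plaques of a topological foliation with $C^1$ leaves and continuous tangent planes, which extends the stable lamination.
\item[(d)] If $z\notin J^+$ tends to a point of $J^+$, and $w$ is a unit vector at $z$ whose angle with this foliation stays bounded below, then $|\mathrm du_z(w)|/|r(z)|\to\infty$.
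\end{itemize}
\end{prop}

\begin{proof}
Put $\Lambda_t=\{z\in\Lambda:\ |\re u|\leq t\}$. Choose $\delta$ so small that the hyperbolic estimates hold near $\Lambda_{d^2\delta}$. Extend $u$ to a continuous map $u_0$ on a neighborhood of $\Lambda$ which agrees with the smooth extension of Lemma \ref{lemma:leaf}(b) near $\{z\in\Lambda:\ \delta/4\leq|\re u|\leq d^2\delta\}$. Let $\cU_0$ be a neighborhood of $\Lambda_{d^2\delta}$ whose closure is compact, avoids $q$, and lies in the domain of $u_0$. Set
\[
\cU=\{z\in\cU_0:\ |\re u_0|<d\delta,\ G^-<\eta\},\qquad \cU_1=\cU\cap\{|\re u_0|<\delta\}.
\]
Any given neighborhood of $\Lambda_{d\delta}$ contains $\cU$ once $\eta$ is small. So we may assume that $e=u_0\circ H-d\cdot u_0$ is a complex valued function on $\cU$ with $|e|<\delta$, which vanishes on $\Lambda$ and wherever $|\re u_0|\geq\delta/2$. We may also assume that, for $z\in\cU$,
\begin{equation}\label{eq:trap}
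H(z)\in\cU\iff z\in\cU_1,\qquad G^-(z)<\eta/d\ \Longrightarrow\ H^{-1}(z)\in\cU .
\end{equation}

Let $n(z)\in\{0,1,\dots,\infty\}$ be the first $n$ for which $H^n(z)\notin\cU_1$, and define
\[
u(z)=u_0(z)+\sum_{0\leq k<n(z)}d^{-k-1}e(H^k(z)).
\]
Each term is continuous, because $e$ vanishes where $|\re u_0|\geq\delta/2$. Hence $u$ is continuous. It satisfies $u\circ H=d\cdot u$ on $\cU_1$, and it equals $u_0$ on $\Lambda$ and near $\cU-\cU_1$. In particular $\cU_1=\{|\re u|<\delta\}$.

If $n(z)$ is finite, then $u$ is smooth near $z$, and $z$ lies in $U^+$ or in $B$ according to the sign of $\re u(z)$. If $n(z)=\infty$, then $\re u(z)=0$. In that case the orbit of $z$ is bounded and does not tend to $q$, so $z\in J^+$.

By \eqref{eq:trap}, the times which an orbit spends in $\cU$ form an interval. So $r$ and $\theta$ are well defined on $\cN$, which gives (a). Also by \eqref{eq:trap}, $\cU=\{z\in\cN:\ |r|<d\delta,\ G^-<\eta\}$. Since $\overline\cU\subset\cU_0$, this gives (b).

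Take a field of thin cones around the tangent lines of $\Lambda_{d\delta}$, and extend it continuously to $\cU$. If the cones are thin enough and $\eta$ is then small enough, the field is invariant and uniformly expanded by $DH$, and $|\mathrm du(w)|\geq c\|w\|$ for cone vectors $w$ over $\cU-\cU_1$, with $c>0$. For a cone vector $w$ at $z\in\cU-J^+$ and $n=n(z)$ we get
\begin{equation}\label{eq:speed}
\frac{|\mathrm du_z(w)|}{|r(z)|}=\frac{|\mathrm du(DH^nw)|}{|r(H^n(z))|}\geq\frac{c}{d\delta}\,\|DH^nw\| .
\end{equation}
So $u$ is a submersion at $z$. A nonzero vector in $\ker\mathrm du_z$ stays outside the cones up to time $n(z)$, and $n(z)\to\infty$ as $z$ tends to a point of $J^+$. Limits of such vectors never enter the interior of the cones, so they are tangent to the stable lamination. Thus the plane field $\ker\mathrm du$ extends continuously to $J^+$, and (d) follows from \eqref{eq:speed}.

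The map $u$ is constant on each local stable manifold, because $H^n$ shrinks the manifold and multiplies the variation of $u$ by $d^n$. Near $x\in J$ take holomorphic coordinates $(\xi,y)$ in which the local unstable and stable manifolds of $x$ are $\{y=0\}$ and $\{\xi=0\}$. The plane field is almost vertical. Hence every point close to $x$ lies on a $C^1$ graph over a fixed disk in the variable $y$, on which $u$ is constant. This graph meets $\{y=0\}$, where $u$ is injective. So $(u,y)$ is injective near $x$, and it is a chart by invariance of domain. Every point of $J^+$ has an iterate in such a chart, which proves (c).
\end{proof}

Define the invariant function $\tau$ on $\cN\cup U^+$ by
\[
\tau=rG^-\ \text{ on }\cN,\qquad \tau=G^+G^-\ \text{ on }U^+ .
\]
By Proposition \ref{prop:ext}(b) and the properness of $G^+G^-$, the sets $\{|\tau|\leq\varepsilon\}\cap U^-$, for small $\varepsilon$, project to a basis of compact neighborhoods of $M/H$ in $U^-/H$. We let $H$ act on $M\times\R$ through the first factor, and we call a map \emph{equivariant} if it commutes with the dynamics.

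\begin{lemma}[\textbf{Collar lemma}]\label{lemma:collar}
For small $\varepsilon>0$ there is an equivariant homeomorphism $C:M\times(-2\varepsilon,2\varepsilon)\to\{|\tau|<2\varepsilon\}\cap U^-$ such that
\begin{equation}\label{eq:C}
C(x,0)=x,\qquad\tau(C(x,t))=t,\qquad\theta(C(x,t))=\theta(x),
\end{equation}
and such that $r(C(x,t))$ is strictly increasing in $t$.
\end{lemma}

\begin{proof}
Fix an invariant Riemannian metric on $U^-$. For $x\in M$ let $\Delta_x$ be the geodesic disk of a small fixed radius which is normal at $x$ to the stable leaf. By Proposition \ref{prop:ext}(c), a branch of $u$ is injective on $\Delta_x$. For small $|t|$ let $c(x,t)$ be the point of $\Delta_x$ where
\[
u=u(x)+t/G^-(x).
\]
The map $c$ is continuous and equivariant, and it preserves $\theta$. If $c(x,t)=c(x',t')$, then $x$ and $x'$ are close and have the same value of $u$, so they lie on one stable plaque. The normal disks along a plaque are disjoint, so $x=x'$ and $t=t'$. All the constants are uniform because $M/H$ is compact. By invariance of domain, $c$ is a homeomorphism onto an invariant neighborhood of $M$.

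For $t\neq0$ the curve $t\mapsto c(x,t)$ is smooth, and $\mathrm du(t\,\partial_tc)=r$. By Proposition \ref{prop:ext}(d), $\|t\,\partial_tc\|\to0$ as $t\to0$, uniformly in $x$. Since $\tau(c(x,t))=t\,G^-(c(x,t))/G^-(x)$, we get
\[
t\,\partial_t\log|\tau(c(x,t))|=1+(\mathrm d\log G^-)(t\,\partial_tc)=1+o(1).
\]
So $\tau$ is strictly increasing along each curve near $t=0$. We obtain $C$ by taking $\tau$ as the parameter.
\end{proof}

\section{A Schwarz lemma on the critical locus}\label{sec:critical}

Let $H\in\Hd$ be arbitrary, and let $\tau=G^+G^-$ on $U^+\cap U^-$. The \emph{critical locus} $\cC$ is the analytic subset of $U^+\cap U^-$ on which $\partial G^+\wedge\partial G^-=0$. We define an invariant function $\lambda:\cC\to\C^*$ by the following equality of covectors on $\C^2$:
\[
\frac{\partial G^-}{G^-}=\lambda\,\frac{\partial G^+}{G^+}.
\]

\begin{lemma}\label{lemma:crit}
The form $\mathrm d\tau\wedge\mathrm d\theta$ vanishes at a point of $U^+\cap U^-$ if and only if the point belongs to $\cC$ and $\re\lambda=-1$ there.
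\end{lemma}

\begin{proof}
Off $\cC$ the forms $\mathrm dG^+$, $\mathrm d\theta$ and $\mathrm dG^-$ are linearly independent. On $\cC$ we have $\mathrm dG^-/G^-=\re\big(\lambda(\mathrm dG^++i\,\mathrm d\theta)\big)/G^+$, and therefore
\[
\mathrm d\tau\wedge\mathrm d\theta=G^-(1+\re\lambda)\,\mathrm dG^+\wedge\mathrm d\theta .\qedhere
\]
\end{proof}

Near infinity the critical locus is governed by the critical points of the polynomials $p_j$, as in \cite{BS5} and \cite{LR}. We need the following form of this fact.

\begin{lemma}\label{lemma:inf}
On $\cC$ we have $\lambda\to1$ as $\tau\to\infty$, uniformly for $H$ in a compact subset of $\Hd$.
\end{lemma}

\begin{proof}
A point $z=(x_0,x_{-1})$ determines a sequence by the rule $x_{n+1}=p_{n+1}(x_n)-a_{n+1}x_{n-1}$, where the indices of $p$ and $a$ are taken modulo $m$. If $z\in U^+\cap U^-$, then $|x_n|\to\infty$ as $n\to\pm\infty$. Choose $k$ with $|x_k|$ minimal. After replacing $z$ by an iterate, we have $0\leq k<m$.

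Write $(s,t,w)=(x_{k+1},x_k,x_{k-1})$, $p=p_{k+1}$ and $b=a_{k+1}$, so that
\[
s+bw=p(t),\qquad |t|\leq\min(|s|,|w|).
\]
Both $(s,t)$ and $(t,w)$ are global coordinates on $\C^2$. Hence $|s|$ and $|w|$ tend to infinity with $\tau$. In each of these coordinate systems $H$ is a cyclic permutation of the original composition. By Lemma \ref{lemma:phi}, $G^\pm$ is a positive constant multiple of $\re\ell^\pm$, where
\[
\ell^+=\log s+O(1/|s|),\qquad \ell^-=\log w+\mathrm{const}+O(1/|w|).
\]
The Cauchy estimates and the relation $b\,\mathrm dw=p'(t)\,\mathrm dt-\mathrm ds$ give
\begin{align*}
s\,\mathrm d\ell^+&=(1+o(1))\,\mathrm ds+o(1)\,\mathrm dt,\\
-bw\,\mathrm d\ell^-&=(1+o(1))\,(\mathrm ds-p'(t)\,\mathrm dt)+o(1)\,\mathrm dt .
\end{align*}
On $\cC$ these two forms are proportional. Therefore $p'(t)\to0$, so $t$ is bounded and $-bw/s\to1$. It follows that $\mathrm d\ell^-/\mathrm d\ell^+\to1$ and $\re\ell^+/\re\ell^-\to1$. The product of these two ratios is $\lambda$.
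\end{proof}

\begin{prop}[\textbf{Schwarz inequality}]\label{prop:schwarz}
If $H$ is solenoidal, then $|\lambda|<1$ on $\cC$. Consequently $\mathrm d\tau\wedge\mathrm d\theta$ has no zeros on $U^+\cap U^-$.
\end{prop}

\begin{proof}
The set $U^+\cap U^-$ is connected by \eqref{eq:nonsep}, and the previous proof shows that $\cC$ is a proper subset. So $\cC$ is a curve. Let $v=\log|\lambda|$. The function $\tau:\cC/H\to(0,\infty)$ is proper, and $v\to0$ as $\tau\to\infty$ by Lemma \ref{lemma:inf}. As $\tau\to0$ we approach the compact set $M/H$. There $\partial G^-/G^-$ is bounded, while $\|\partial G^+\|/G^+\to\infty$ by Proposition \ref{prop:ext}(d). Hence $v\to-\infty$ as $\tau\to0$.

On the normalization of $\cC$, the functions $G^\pm$ are positive and harmonic, and $\lambda G^-/G^+$ is holomorphic without zeros. In a local coordinate put $\rho=|\nabla G^+|^2/(G^+)^2$. Then $\Delta\log G^+=-\rho$ and $\Delta\log G^-=-|\lambda|^2\rho$, so
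\begin{equation}\label{eq:laplace}
\Delta v=(e^{2v}-1)\rho,\qquad\Delta\log\tau=-(e^{2v}+1)\rho .
\end{equation}

Suppose that $v\geq0$ somewhere. Then $v$ attains a nonnegative maximum on $\cC$. The first equation in \eqref{eq:laplace} has the form $\Delta v=cv$ with $c\geq0$ continuous. By the strong maximum principle, $v$ is constant on some irreducible component $\cC_0$.

It follows that $\tau$ is bounded away from zero on $\cC_0$. The image of $\cC_0$ is an irreducible component of $\cC/H$, hence closed, so $\tau$ attains a minimum on it. By the second equation in \eqref{eq:laplace}, $\tau$ is constant on $\cC_0$ and $\rho=0$. Then both $G^+$ and $G^-$ are constant on $\cC_0$, which is therefore a compact curve in $\C^2$. This is impossible. The last assertion follows from Lemma \ref{lemma:crit}.
\end{proof}

\section{A trivialization of the escaping set $U^-$}\label{sec:triv}

The Schwarz inequality allows us to prolong the collar of $M$ to infinity.

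\begin{lemma}[\textbf{Product lemma}]\label{lemma:product}
Let $H$ be solenoidal. The restriction of $C$ to $M\times(-\varepsilon,\varepsilon]$ extends to an equivariant open embedding $C:M\times(-\varepsilon,\infty)\to U^-$ which satisfies \eqref{eq:C} and maps $M\times(0,\infty)$ onto $U^+\cap U^-$.
\end{lemma}

\begin{proof}
The distribution $\ker\mathrm d\theta$ is invariant. By Proposition \ref{prop:schwarz} and a partition of unity on the quotient, there is a smooth invariant vector field $X$ on $U^+\cap U^-$ with $\mathrm d\tau(X)=1$ and $\mathrm d\theta(X)=0$. Since $\tau$ is proper on the quotient, the flow of $X$ carries each positive level set of $\tau$ onto every other. For $t\geq\varepsilon$ we let $C(x,t)$ be the image of $C(x,\varepsilon)$ under the flow at time $t-\varepsilon$.
\end{proof}

The next lemma does not use hyperbolicity. That the topology of the escaping set is independent of the coefficients goes back to \cite{HOV1}. Here we also have to keep track of the external angle of the opposite escaping set. For $R>0$ put
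\[
Y_R=\{z\in U^-:\ G^+(z)G^-(z)\leq R\}.
\]
Objects associated with a second map $H'$ will carry a prime.

\begin{lemma}[\textbf{Deformation lemma}]\label{lemma:deform}
Let $H,H'\in\Hd$. For every sufficiently large $R$ there is a diffeomorphism $\Phi:Y_R\to Y'_R$ such that $\Phi\circ H=H'\circ\Phi$, and such that $\theta'\circ\Phi=\theta$ on $\partial Y_R$.
\end{lemma}

\begin{proof}
Join $H$ to $H'$ by a smooth path in $\Hd$ with parameter $s\in[0,1]$. Let $\mathcal Y$ be the set of pairs $(s,z)$ such that $z$ belongs to the set $Y_R$ of the map with parameter $s$. The dynamics defines a free and properly discontinuous action of $\Z$ on $\mathcal Y$, with compact quotient.

For $R$ large, Lemmas \ref{lemma:crit} and \ref{lemma:inf} show that the forms $\mathrm ds$, $\mathrm d\tau$ and $\mathrm d\theta$ on $\mathcal Y$ are independent near $\{\tau=R\}$. A partition of unity gives a smooth invariant vector field $X$ with $\mathrm ds(X)=1$ everywhere and $\mathrm d\tau(X)=\mathrm d\theta(X)=0$ near $\{\tau=R\}$. By compactness its flow carries the fiber $s=0$ onto the fiber $s=1$. This is the map $\Phi$.
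\end{proof}

\section{Main results}\label{sec:main}

\begin{thm}\label{thm:main}
Let $H,H'\in\Hd$ be hyperbolic, and suppose that their forward Julia sets are topological $3$-manifolds. Then there is a homeomorphism $F$ of $\C^2$ for which the following diagram commutes:
\[
\begin{CD}
\C^2 @>H>> \C^2\\
@VFVV @VVFV\\
\C^2 @>H'>> \C^2
\end{CD}
\]
\end{thm}

\begin{proof}
We construct $F$ on $U^-$, adjust it near $M$, and then extend it to $\Lambda$ and to $q$.

\medskip\noindent\textbf{The conjugacy on $U^-$.}
Take $C$ and $C'$ from Lemma \ref{lemma:product}, with the same $\varepsilon$, and take $R$ and $\Phi$ from Lemma \ref{lemma:deform}. The relation
\[
\Phi(C(x,R))=C'(h(x),R)
\]
defines an equivariant homeomorphism $h:M\to M'$ with $\theta'\circ h=\theta$. Extend $\Phi$ to a homeomorphism $Y_{2R}\to Y'_{2R}$ by setting $\Phi(C(x,t))=C'(h(x),t)$ for $R\leq t\leq2R$.

Choose a homeomorphism $\sigma:(-\varepsilon,0]\to(-\varepsilon,2R]$ which is the identity on $(-\varepsilon,-\varepsilon/2]$. Define the stretching map
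\[
S:K^+\cap U^-\to Y_{2R}
\]
by $S(C(x,t))=C(x,\sigma(t))$ on the collar, and as the identity elsewhere. It is an equivariant homeomorphism. Define $S'$ in the same way, and put
\[
F=(S')^{-1}\circ\Phi\circ S\ \text{ on }K^+\cap U^-,\qquad F(C(x,t))=C'(h(x),t)\ \text{ for }t\geq0 .
\]
The second formula also holds for $-\varepsilon_0\leq t\leq0$, where $\sigma(-\varepsilon_0)=R$. So $F$ is an equivariant homeomorphism from $U^-$ onto $(U^-)'$.

\medskip\noindent\textbf{The adjustment near $M$.}
The functions $r$ and $r'$ increase strictly along the collar lines near $t=0$. Hence, for some $\varepsilon_1<\varepsilon_0$, the equation
\[
r'\big(C'(h(x),\kappa_x(t))\big)=r(C(x,t)),\qquad |t|\leq\varepsilon_1,
\]
defines an increasing function $\kappa_x$ with values in $(-\varepsilon_0,\varepsilon_0)$. It depends continuously on $x$, and $\kappa_{H(x)}=\kappa_x$. Extend it by affine interpolation to a homeomorphism of $[-\varepsilon_0,\varepsilon_0]$, and redefine $F(C(x,t))=C'(h(x),\kappa_x(t))$ for $|t|\leq\varepsilon_0$. The map $F$ is still an equivariant homeomorphism, and now
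\begin{equation}\label{eq:preserve}
r'\circ F=r,\qquad\theta'\circ F=\theta,\qquad (G^-)'\circ F\leq A\,G^-\qquad\text{on }\{|\tau|\leq\varepsilon_1\}\cap U^- .
\end{equation}
Here the constant $A$ exists because the ratio of the two Green functions is continuous and invariant, and the set has compact quotient. The inverse map satisfies relations of the same form.

\medskip\noindent\textbf{The extension to $\Lambda$.}
Let $z\in\Lambda$. We claim that $F$ has a limit at $z$, and that the limit lies in $\Lambda'$. After replacing $z$ by a backward iterate, we may assume that $|r(z)|<\min(\delta,\delta')/2$.

Let $Q_1\supset Q_2\supset\cdots$ be balls shrinking to $z$, and put $Q_k^*=Q_k-K^-$. The functions $G^-$ and $\tau$ are continuous near $z$ and vanish at $z$. So, if $Q_1$ is small, it lies in $\cU$ and \eqref{eq:preserve} holds on $Q_1^*$. By Proposition \ref{prop:ext}(b), we may also assume that $F(Q_1^*)$ lies in a compact subset of $\cU'$.

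The continuous function $u'\circ F-u$ on $Q_1^*$ takes values in the countable group $2\pi i\Z[1/d]\big/2\pi i\Z$. By \eqref{eq:nonsep} the sets $Q_k^*$ are connected, so this function is constant. The cluster set
\[
\bigcap_{k\geq1}\overline{F(Q_k^*)}
\]
is a decreasing intersection of continua, hence a continuum. On it $u'$ is constant and, by \eqref{eq:preserve}, $(G^-)'$ vanishes. So it lies in a fiber of $u'|_{\Lambda'}$, and it is a point by Lemma \ref{lemma:leaf}(c). This proves the claim.

Since $U^-$ is dense, $F$ extends to a continuous map $\C^2-\{q\}\to\C^2-\{q'\}$. The same argument applies to $F^{-1}$. By density the two extensions are inverse to each other and equivariant. They match $J^+$ with $(J^+)'$, and $B-\{q\}$ with $B'-\{q'\}$.

\medskip\noindent\textbf{The extension to the fixed point.}
Put $F(q)=q'$. Let $N\subset B$ be a compact neighborhood of $q$ with $H(N)\subset\operatorname{int}N$, and let $D=N-\operatorname{int}H(N)$. A sequence of points $z_k\neq q$ tending to $q$ can be written as $z_k=H^{n_k}(w_k)$, with $w_k\in D$ and $n_k\to+\infty$. Since $F(D)$ is compact in $B'$, we get $F(z_k)=(H')^{n_k}(F(w_k))\to q'$. The same holds for the inverse, so $F$ is a homeomorphism of $\C^2$.
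\end{proof}

To complete the classification we have to distinguish the perturbative examples from one another. We use the torus decomposition of $M/H$, in the spirit of the study of the sphere at infinity by Hubbard, P.~Papadopol and V.~Veselov \cite{HPV}.

\begin{thm}\label{thm:class}
Two solenoidal maps $H\in\Hd$ and $H'\in\mathcal H_{\mathbf d'}$ are topologically conjugate on $\C^2$ if and only if $\mathbf d'$ is a cyclic permutation of $\mathbf d$. Every sequence $\mathbf d$ occurs.
\end{thm}

\begin{proof}
Existence was noted in Section \ref{sec:prelim}. Sufficiency follows from Theorem \ref{thm:main} after a cyclic permutation of the factors.

For necessity, Theorem \ref{thm:main} allows us to assume that both maps are the perturbative examples. The closed $3$-manifold $M/H$ is then obtained by gluing, in cyclic order, the pieces
\[
E_j=T_j-\operatorname{int}H_j(T_{j-1}).
\]
By \eqref{eq:cable}, $E_j$ is a cable space. It has a unique Seifert fibration, with base an annulus and one singular fiber, of order $d_j$. A regular fiber meets the meridian $d_j\geq2$ times on the outer boundary torus and once on the inner one. The gluing maps send meridians to meridians, so they never match the fibers. Hence the $E_j$ are the pieces of the canonical torus decomposition of $M/H$, which is unique up to isotopy \cite{JS}.

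A conjugacy preserves $J^+$ and $K^-$, so it gives a homeomorphism $M/H\to M'/H'$ with an equivariant lift $M\to M'$. This homeomorphism matches the pieces, with their cyclic order and the orders of their singular fibers.
\end{proof}

We now recall Hubbard's model. Let $\sigma_2:\s^3\to\s^3$ be the solenoidal homeomorphism of degree two from \cite{HOV1}. It has an attracting solenoid and a repelling solenoid $\Sigma$. In polar coordinates $(\varrho,\omega)$ on $\R^4$, the model is the map
\[
g(\varrho,\omega)=(\varrho^2,\sigma_2(\omega))\qquad\text{on}\qquad\R^4-\{(\varrho,\omega):\ \varrho\geq1,\ \omega\in\Sigma\}.
\]
Bonnot \cite{Bo} proved that $(x^2+c-ay,x)$ is conjugate to $g$ when $x^2+c$ has an attracting fixed point and $|a|$ is small enough, depending on $c$.

\begin{cor}\label{cor:quadratic}
Let $c\in\C$ and $a\in\C^*$. The map $H(x,y)=(x^2+c-ay,x)$ is topologically conjugate to $g$ if and only if it is hyperbolic and $J^+$ is a topological $3$-manifold. In that case $K^+$ is homeomorphic to the closed $4$-ball minus $\Sigma$, and $J^+$ is homeomorphic to $\s^3-\Sigma$.
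\end{cor}

\begin{proof}
If $H$ is solenoidal, Theorem \ref{thm:main} conjugates it to a map covered by Bonnot's theorem. Conversely, suppose that $H$ is conjugate to $g$, hence to a solenoidal map. Then $J^+$ is a manifold. Also $H$ has an attracting fixed point, so $|a|<1$. Among dissipative polynomial automorphisms of $\C^2$, hyperbolicity is invariant under topological conjugacy, by a theorem of Bedford and R.~Dujardin \cite{BD}. The descriptions of $K^+$ and $J^+$ are read from the model.
\end{proof}

\begin{remark}
It follows that the quotient $\s^1\times\C/\Gamma$ constructed in \cite{T} for one small perturbation of $x^2$, with its model map, describes the dynamics on $J^+$ of every solenoidal quadratic H\'enon map.
\end{remark}

\section{Beyond the manifold case}\label{sec:beyond}

Our theorem does not cover hyperbolic maps with connected Julia set for which $J^+$ is pinched, such as perturbations of $x^2-1$. In that case $K^+\cap U^-$ is not a manifold with boundary, and the stretching map $S$ cannot be a homeomorphism. We do not know whether the identifications between external rays then determine the conjugacy class on $\C^2$.

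The theorem also does not decide whether the solenoidal maps form a connected subset of $\Hd$, since the path used in Lemma \ref{lemma:deform} is free to leave the hyperbolic locus. It does show that if there are several components, no invariant of topological conjugacy can tell them apart.

\begin{thebibliography}{HOV2}

\bibitem[A1]{A1} L.~Ahlfors, \emph{An extension of Schwarz's lemma}, Trans. Amer. Math. Soc. 43 (1938).

\bibitem[A2]{A2} L.~Ahlfors, \emph{Lectures on quasiconformal mappings}, Van Nostrand, 1966.

\bibitem[BD]{BD} E.~Bedford, R.~Dujardin, \emph{Topological and geometric hyperbolicity criteria for polynomial automorphisms of $\C^2$}, Ergodic Theory Dynam. Systems 42 (2022).

\bibitem[BK]{BK} E.~Bedford, K.~Kim, \emph{No smooth Julia sets for polynomial diffeomorphisms of $\C^2$ with positive entropy}, arXiv:1506.01456.

\bibitem[BS1]{BS1} E.~Bedford, J.~Smillie, \emph{Polynomial diffeomorphisms of $\C^2$: currents, equilibrium measure and hyperbolicity}, Invent. Math. 103 (1991), 69--99.

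\bibitem[BS2]{BS2} E.~Bedford, J.~Smillie, \emph{Polynomial diffeomorphisms of $\C^2$. II: Stable manifolds and recurrence}, J. Amer. Math. Soc. 4 (1991), 657--679.

\bibitem[BS5]{BS5} E.~Bedford, J.~Smillie, \emph{Polynomial diffeomorphisms of $\C^2$. V: Critical points and Lyapunov exponents}, J. Geom. Anal. 8 (1998).

\bibitem[BS6]{BS6} E.~Bedford, J.~Smillie, \emph{Polynomial diffeomorphisms of $\C^2$. VI: Connectivity of $J$}, Ann. of Math. 148 (1998), 695--735.

\bibitem[BS7]{BS7} E.~Bedford, J.~Smillie, \emph{Polynomial diffeomorphisms of $\C^2$. VII: Hyperbolicity and external rays}, Ann. Sci. \'Ecole Norm. Sup. 32 (1999), 455--497.

\bibitem[Bo]{Bo} S.~Bonnot, \emph{Topological model for a class of complex H\'enon mappings}, Comment. Math. Helv. 81 (2006).

\bibitem[Br]{Br} G.~Bredon, \emph{Sheaf theory}, 2nd ed., Springer, 1997.

\bibitem[BJ]{BJ} G.~Buzzard, A.~Jenkins, \emph{Holomorphic motions and structural stability for polynomial automorphisms of $\C^2$}, Indiana Univ. Math. J. 57 (2008).

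\bibitem[DL]{DL} R.~Dujardin, M.~Lyubich, \emph{Structure of hyperbolic polynomial automorphisms of $\C^2$ with disconnected Julia sets}, arXiv:2309.14135.

\bibitem[FM]{FM} S.~Friedland, J.~Milnor, \emph{Dynamical properties of plane polynomial automorphisms}, Ergodic Theory Dynam. Systems 9 (1989), 67--99.

\bibitem[FS]{FS} J.~E.~Forn\ae ss, N.~Sibony, \emph{Complex H\'enon mappings in $\C^2$ and Fatou--Bieberbach domains}, Duke Math. J. 65 (1992).

\bibitem[HOV1]{HOV1} J.~Hubbard, R.~Oberste-Vorth, \emph{H\'enon mappings in the complex domain I: The global topology of dynamical space}, Publ. Math. IH\'ES 79 (1994), 5--46.

\bibitem[HOV2]{HOV2} J.~Hubbard, R.~Oberste-Vorth, \emph{H\'enon mappings in the complex domain II: Projective and inductive limits of polynomials}, arXiv:math/9401224.

\bibitem[HPV]{HPV} J.~Hubbard, P.~Papadopol, V.~Veselov, \emph{A compactification of H\'enon mappings in $\C^2$ as dynamical systems}, Acta Math. 184 (2000).

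\bibitem[HW]{HW} W.~Hurewicz, H.~Wallman, \emph{Dimension theory}, Princeton University Press, 1941.

\bibitem[JS]{JS} W.~Jaco, P.~Shalen, \emph{Seifert fibered spaces in $3$-manifolds}, Mem. Amer. Math. Soc. 21 (1979), no.~220.

\bibitem[LR]{LR} M.~Lyubich, J.~Robertson, \emph{The critical locus and rigidity of foliations of complex H\'enon maps}, preprint.

\bibitem[S]{S} Z.~S\l odkowski, \emph{Holomorphic motions and polynomial hulls}, Proc. Amer. Math. Soc. 111 (1991).

\bibitem[T]{T} R.~Tanase, \emph{Complex H\'enon maps and discrete groups}, arXiv:1503.03665.

\end{thebibliography}

\end{document}
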